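# The unstable spectra of radially symmetric flows of an ideal incompressible fluid

Claude

*Autonomous unpublished manuscript*

## § 0. Introduction

In this paper we determine which sets can occur as the unstable spectrum of a smooth radially symmetric flow of an ideal incompressible fluid in the plane.

Let $\Omega$ be the angular velocity of such a flow, written as a function of $t=\log|x|$. Exponentially growing perturbations with azimuthal wave number $m\ge1$ correspond to decaying solutions of Rayleigh's equation

$$-\psi''+m^2\psi+\frac{\Omega''+2\Omega'}{\Omega-\mu}\,\psi=0,\qquad \operatorname{Im}\mu>0. \tag{0.1}$$

Denote the set of such $\mu$ by $\mathcal U_m$. For his non-uniqueness theorem, M. Vishik [V] constructed a flow whose vorticity equals $|x|^{-\alpha}$ near infinity and for which, for *some* $m\ge2$, the set $\mathcal U_m$ is one point and $\mathcal U_{m+1},\mathcal U_{m+2},\dots$ are empty. A full account, with a completed proof that the eigenvalue is simple, is in [AB]. Castro, Faraco, Mengual and Solera [CF] found for each $m\ge2$ a smooth compactly supported vorticity with $\mathcal U_m\ne\emptyset$. They do not describe the rest of the spectrum.

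Finer spectral information is needed in recent work on non-uniqueness. The simplicity of Vishik's eigenvalue is used in [ACM], and Coiculescu [Co] verifies by interval arithmetic that a particular vortex has a dominant simple eigenvalue with $m=3$.

We prove three results.

1. For each $m\ge2$, the possible sets $\mathcal U_m$, with multiplicities, are exactly the bounded sets satisfying the conditions of Blaschke and Carleson. They can be prescribed independently at any finite number of wave numbers, with all the other wave numbers stable.
2. The only restriction on the whole sequence $(\#\mathcal U_m)_{m\ge1}$, whose terms may be infinite, is $\#\mathcal U_1=0$.
3. In Vishik's own class of profiles, every finite interval of integers $\ge2$ is the exact set of unstable wave numbers of some flow. In particular his theorem holds for every $m\geq 2$, with the lower wave numbers stable as well.

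We do not characterize the positions of the eigenvalues at infinitely many wave numbers simultaneously.

Several ideas come from earlier work. The conditions of Blaschke and Carleson describe the zeros of analytic functions that are smooth up to the boundary (Carleson [Ca], Taylor and Williams [TW], Nelson [N]), and the first step of § 3 is the construction from that theory. Pavlov [P] brought such conditions into the study of non-self-adjoint Schrödinger operators. The leading-order dispersion relation for a thin layer of vorticity is that of Balmforth, del-Castillo-Negrete and Young [BCY]. Here we show that the errors in this approximation can be removed exactly. We use Howard's identity [H] and the argument of Arnold's second stability theorem [A]. The counting formula of § 6 is a version for the whole plane of the criteria for shear flows in [RS], [BM], [HMH]. For profiles whose vorticity has two critical points it is Theorem 10.1 of [V].

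## § 1. Linearized stability problem. Preliminaries and the formulation of the main theorems

Let $G\in C^\infty(\mathbb R^2)$ be a real radial vorticity, written as a function of $t$. Then

$$\Omega(t)=\int_{-\infty}^te^{-2(t-\tau)}G(\tau)\,d\tau,\qquad G=\Omega'+2\Omega,\qquad A:=G'=\Omega''+2\Omega'.$$

We write $\Omega\in\mathcal V_0$ if $G$ has compact support in $\mathbb R^2$. For $\alpha\in(0,2)$ we write $\Omega\in\mathcal V_\alpha$ if $G(t)=e^{-\alpha t}$ for large $t$. In both cases all derivatives of $\Omega$ decay exponentially as $t\to\pm\infty$.

Vishik's class $\mathcal C\subset\mathcal V_\alpha$ is defined by three conditions: $\Omega'<0$; $\Omega=\Omega(-\infty)-c_0e^{2t}$ near $-\infty$; and $A$ has exactly two zeros $a<b$, with $A'(a)>0>A'(b)$.

Let $\mathbb H$ be the upper half-plane. For complex $V\in L^1(\mathbb R)$ the equation $-\psi''+m^2\psi+V\psi=0$ has Jost solutions $\psi_\pm\sim e^{\mp mt}$, $t\to\pm\infty$. The function

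$$d_m(V)=\frac{\psi_-'\psi_+-\psi_-\psi_+'}{2m}=\lim_{t\to+\infty}e^{-mt}\psi_-(t)$$

is entire on $L^1$, bounded on bounded sets, and $d_m(0)=1$. Put

$$V_\mu=\frac A{\Omega-\mu},\qquad D_m(\mu)=d_m(V_\mu).$$

Then $D_m$ is holomorphic in $\mathbb H$, tends to $1$ at infinity, and $\mathcal U_m$ is its set of zeros. A point $\mu\in\mathcal U_m$ gives the eigenvalue $-im\mu$ of the linearized Euler equations.

We count the points of $\mathcal U_m$ with the orders of the zeros. These are the algebraic multiplicities, since by the Jost–Pais formula [GM] $D_m$ is the perturbation determinant of the linearized operator $\Omega+A(m^2-\partial_t^2)^{-1}$ relative to $\Omega$.

**Definition.** A set $Z\subset\mathbb H$, whose points carry finite multiplicities, is *admissible* if it is bounded and

$$\sum_{\zeta\in Z}\operatorname{Im}\zeta<\infty,\qquad \int_{\mathbb R}\log^+\frac1{\operatorname{dist}(x,Z)}\,dx<\infty. \tag{1.1}$$

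Every finite set is admissible, including the empty set. So is $\{i/k^2:k\ge1\}$.

**Theorem 1.1.** (i) *If $\Omega\in\mathcal V_0$ or $\Omega\in\mathcal V_\alpha$, then $\mathcal U_1=\emptyset$ and $\mathcal U_m$ is admissible for every $m\ge2$.*

(ii) *Conversely, let $Z_2,\dots,Z_n$ be any admissible sets. There exists $\Omega\in\mathcal V_0$ such that, with multiplicities,*
$$\mathcal U_m=Z_m\quad(2\le m\le n),\qquad \mathcal U_m=\emptyset\quad(m>n).$$

(iii) *For any $\alpha\in(0,2)$ the same holds with $\Omega\in\mathcal V_\alpha$ and $\mathcal U_m=Z_m+c$, for some real $c$ independent of $m$.*

The translation in (iii) does not change the growth rates. Since the geometric multiplicity in (0.1) is one, Jordan blocks of every size occur.

**Theorem 1.2.** *Let $\alpha\in(0,2)$ and $\nu_m\in\{0,1,2,\dots,\infty\}$, $m\ge1$. There exists $\Omega\in\mathcal V_\alpha$ with $\#\mathcal U_m=\nu_m$ for all $m$ if and only if $\nu_1=0$. One can choose $\Omega$ so that $\Omega'<0$ and all points of every $\mathcal U_m$ are simple.*

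**Theorem 1.3.** *For any $\alpha\in(0,2)$ and any integers $2\le p\le q$ there exists $\Omega\in\mathcal C$ such that $\mathcal U_m$ is one simple point for $p\le m\le q$, and $\mathcal U_m=\emptyset$ for every other $m\ge1$.*

Theorem 1.1 is proved in §§ 2–5, and Theorems 1.2 and 1.3 in §§ 6–7.

We record Howard's identity. The function $\varphi=e^t(\Omega-\mu)$ solves (0.1) with $m=1$. If $\psi$ solves (0.1) and $\xi=\psi/\varphi$, then
$$(\varphi^2\xi')'=(m^2-1)\varphi^2\xi.$$

For $m=1$ and $\psi=\psi_-$, the constant $\varphi^2\xi'=\psi'\varphi-\psi\varphi'$ is zero, as one sees at $-\infty$. So $\psi_-$ is a multiple of $\varphi$ and does not decay at $+\infty$. This proves the classical fact that $\mathcal U_1=\emptyset$.

Let $m\ge2$, and let $\Delta$ be the line or a half-line. If $\psi$ decays at the infinite ends of $\Delta$ and vanishes at a finite end, then

$$\int_\Delta\varphi^2\big(|\xi'|^2+(m^2-1)|\xi|^2\big)\,dt=0. \tag{1.2}$$

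For strictly monotone $\Omega$ and $\psi\not\equiv0$, the imaginary part of (1.2) shows that $\Omega-\operatorname{Re}\mu$ changes sign in $\Delta$.

## § 2. The necessary conditions

In this section $\Omega$ and $m\ge2$ are fixed, and constants may depend on them.

**Lemma 2.1.** *Let $T\ge1$, $\lambda\ge m$ and $V=v+w'$, where $w\in C^1$ is supported in $[-T,T]$ and*
$$\|w\|_{L^1}+\|w\|_{L^2}\le1,\qquad \|v\|_{L^1}\le\lambda^2,\qquad \int_{|t|>T}|v|\le2.$$
*Then $|d_m(V)|\le e^{C\lambda T}$.*

Proof. Put $q=\psi'-w\psi$. Then $\psi'=w\psi+q$ and $q'=(m^2+v-w^2)\psi-wq$. For $|t|>T$ the quantity $|\psi|+|q|/m$ grows at a rate at most $m+|v|/m$. For $|t|\le T$ the quantity $|\psi|+|q|/\lambda$ grows at a rate at most $\lambda+|w|+(|v|+|w|^2)/\lambda$. Apply this to $\psi_-$. QED.

For $\delta\in(0,\frac12)$ let $T=C_0\log(1/\delta)$. We choose $C_0$ so that $T\ge1$, $|\Omega'|<\delta/2$ for $|t|\ge T$, and $\int_{|t|>T}(|\Omega'|+|A|)\le\delta^2$. Let $\Sigma_\delta\subset\mathbb R$ be the $2\delta^2$-neighborhood of $\{\Omega(t):|\Omega'(t)|\le\delta\}$.

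**Lemma 2.2.** *We have $|\Sigma_\delta|\le CT\delta$. Let $x\in\mathbb R\setminus\Sigma_\delta$, and let $\mu,\nu\in\mathbb H$ lie within distance $\delta^2$ of $x$. Then $V_\mu-V_\nu=u+w'$, where $w$ is supported in $[-T,T]$ and*
$$\|u\|_{L^1}+\|w\|_{L^1}+\|w\|_{L^2}\le C_1\delta^{-4}|\mu-\nu|^{1/2}.$$

Proof. Cover $[-T,T]$ by $O(T/\delta)$ intervals of length $\delta$. On each interval containing a point with $|\Omega'|\le\delta$, the oscillation of $\Omega$ is $O(\delta^2)$. The same is true on the two half-lines $|t|>T$. This gives the first statement.

Let $\chi=\chi_0(\Omega'/\delta)$ be a smooth cutoff equal to $0$ where $|\Omega'|\le\delta/2$ and to $1$ where $|\Omega'|\ge\delta$. Put $b=\chi A/\Omega'$, so that $|b|\le C\delta^{-1}$ and $|b'|\le C\delta^{-2}$. With $\ell(y)=\log(\mu-y)-\log(\nu-y)$ take

$$w=b\,\ell(\Omega),\qquad u=(1-\chi)(V_\mu-V_\nu)-b'\ell(\Omega).$$

Where $\chi\ne1$ we have $|\Omega-\mu|,|\Omega-\nu|\ge\delta^2$. Hence the first term of $u$ has $L^1$ norm at most $C\delta^{-4}|\mu-\nu|$.

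By Plancherel's theorem,
$$\|\ell\|_{L^2}^2\le C\int_0^\infty\min(2,k|\mu-\nu|)^2k^{-2}\,dk\le C|\mu-\nu|.$$
The support of $\chi$ is covered by $O(T/\delta)$ intervals on which $|\Omega'|\ge\delta/4$. So the integral of $|\ell(\Omega)|^2$ over this support is at most $CT\delta^{-2}|\mu-\nu|$. The estimate follows, since $T\le C/\delta$. QED.

**Proof of Theorem 1.1 (i).** The set $\mathcal U_m$ is bounded. Let $X$ be a bounded interval containing all real points within distance $1$ of $\mathcal U_m$ or of the range of $\Omega$. For $\operatorname{Re}\mu\notin X$ we have $|D_m(\mu)|\le C_2$.

Let $\delta$ run over the powers of $\frac12$ below a small constant, and put $\eta=\delta^9$. By Fubini's theorem, $\int_X\|V_{x+i\eta}\|_{L^1}\,dx\le C\log(1/\delta)$. Hence the set

$$E_\delta=\{x\in X:\ x\in\Sigma_\delta\ \text{ or }\ \|V_{x+i\eta}\|_{L^1}>1/\delta\}$$

has measure at most $C\delta\log(1/\delta)$. For almost every $x\in X$ there is a largest $\delta=\delta(x)$ with $x\notin E_\delta$, and

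$$\int_X\delta(x)^{-2/3}\,dx\le C+C\sum_\delta\delta^{1/3}\log(1/\delta)<\infty. \tag{2.1}$$

Fix such an $x$, with $\delta=\delta(x)$. We apply Lemma 2.1 with $\lambda=m\delta^{-1/2}$, so that $\lambda T\le C\delta^{-2/3}$. For $\kappa\ge\eta$ we have $|V_{x+i\kappa}|\le|V_{x+i\eta}|$ and $\int_{|t|>T}|V_{x+i\eta}|\le1$, so the lemma applies to $V_{x+i\kappa}$.

Now let $\mu,\nu\in\mathbb H$ lie within distance $\eta$ of $x$. By Lemma 2.2, Lemma 2.1 also applies to $V_\nu+s(V_\mu-V_\nu)$ for all complex $s$ with $|s|\le(2C_1)^{-1}\delta^4|\mu-\nu|^{-1/2}$. This radius is at least $1$. Using the Schwarz lemma in $s$, we obtain

$$|D_m(x+i\kappa)|\le e^{C\delta^{-2/3}}\quad(\kappa>0),\qquad |D_m(\mu)-D_m(\nu)|\le e^{C\delta^{-2/3}}|\mu-\nu|^{1/2}. \tag{2.2}$$

By (2.1) and (2.2), the subharmonic function $\log^+|D_m/C_2|$ has uniformly bounded integrals over horizontal lines. It therefore has a harmonic majorant, that is, $D_m$ belongs to the Nevanlinna class. The zeros of such a function satisfy the Blaschke condition, and the logarithm of the modulus of its boundary values is locally integrable [G, Chapters I, II]. This gives the first condition in (1.1).

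If $\zeta\in\mathcal U_m$ and $|\zeta-x|\le\eta$, then (2.2) gives $|D_m(x+i0)|\le e^{C\delta^{-2/3}}|\zeta-x|^{1/2}$. Consequently
$$\log^+\frac1{\operatorname{dist}(x,\mathcal U_m)}\le C\delta(x)^{-2/3}+2\big|\log|D_m(x+i0)|\big|,$$
and the right side is integrable over $X$. QED.

## § 3. A model dispersion function

Write
$$Sf(z)=\int\frac{f(x)}{x-z}\,dx.$$
On the real axis we always take boundary values from $\mathbb H$.

Let $\mathcal A$ be the algebra of bounded holomorphic functions in $\mathbb H$ that are smooth on $\overline{\mathbb H}$ and real on $\mathbb R$ outside a compact interval. By reflection and Cauchy's formula, its elements are exactly the functions $F=F(\infty)+Sf$ with real $F(\infty)$ and real $f=\pi^{-1}\operatorname{Im}F\in C_0^\infty(\mathbb R)$.

**Proposition 3.1.** *Let $Z$ be admissible and let $j\ge2$ be an integer. There is a real $f\in C_0^\infty(\mathbb R)$ with $\int f=0$ such that the zeros of $2j+Sf$ in $\mathbb H$ are exactly $Z$, and $\inf_{\mathbb H}|2m+Sf|>0$ for every integer $m\ge2$, $m\ne j$.*

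Proof. 1. We construct $F_0\in\mathcal A$ with $F_0(\infty)=1$ and with zeros $Z$.

Let $d(x)=\min(1,\operatorname{dist}(x,Z))$. By (1.1), $\sum_l|\{d\le2^{-l}\}|<\infty$. Choose $0\le c_l\le l$ with $c_l\to\infty$ and $\sum_{l\ge2} c_l|\{d\le2^{1-l}\}|<\infty$. Choose smooth $0\le\chi_l\le1$, equal to $1$ on $\{d\le2^{-l}\}$ and supported in $\{d\le2^{1-l}\}$, with $|\chi_l^{(k)}|\le C_k2^{lk}$.

The function $h=\sum_{l\ge2}c_l\chi_l$ is integrable and has compact support. On $\{d>0\}$ it satisfies $|h^{(k)}|\le C_kd^{-k-1}$, and $e^{-h}\le C_Nd^N$ for every $N$. Put

$$B(z)=\prod_{\zeta\in Z}\frac{z-\zeta}{z-\bar\zeta},\qquad F_1=B\exp(iSh/\pi).$$

Then $|F_1|\le1$ in $\mathbb H$, and $|F_1|=e^{-h}$ on $\{d>0\}$. On that set $|B^{(k)}|\le C_kd^{-2k}$, as one sees by differentiating $B'/B$ and using (1.1). Splitting $h$ with a cutoff at distance $d(x)/2$ from $x$ gives $|(Sh)^{(k)}|\le C_kd^{-k-2}$.

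Thus every derivative of the boundary function of $F_1$ is $O(d^N)$ for every $N$. Extended by zero to the null set $\{d=0\}$, this function is smooth on $\mathbb R$. Hence its Poisson integral $F_1$ is smooth on $\overline{\mathbb H}$.

Near infinity $F_1=e^{i\theta}$, with $\theta$ analytic, real on $\mathbb R$, and $\theta(\infty)=0$. Take a real $\tilde\theta\in C^\infty(\mathbb R)$ equal to $\theta$ for large $|x|$. It belongs to every $H^k(\mathbb R)$, so $S\tilde\theta$ is bounded, smooth on $\overline{\mathbb H}$, and tends to zero at infinity. The function $F_0=F_1\exp(-S\tilde\theta/\pi)$ has the required properties.

2. We construct $U\in\mathcal A$ without zeros in $\mathbb H$, such that $U(\infty)=2j$, $|U(0)|\sup|F_0|<1$, and $U(\overline{\mathbb H})$ does not meet $(-\infty,2j-1]$.

Take a smooth $u_1\ge0$ supported in $(-2,-1)$ with $Su_1(0)=-2j$. Choose $r>2$ so that $|Su_1(x)|<\frac12$ for real $|x|\ge r$. Take a smooth $u_2\ge0$ that is positive exactly on $(-r,r)$, and put $U=2j+Su_1+\delta Su_2$ with $\delta>0$ small. Then $\operatorname{Im}U>0$ in $\mathbb H$ and on $(-r,r)$, while $U>2j-1$ on the rest of $\mathbb R$. Also $U(0)=O(\delta)$.

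3. We need $F=2j+Sf$ to stay away from the set $Y=\{2(j-m):m\ge2,\ m\ne j\}$. This set lies in $(-\infty,2j-4]$ and at distance at least $2$ from the origin.

Consider $F_2(z)=F_0(z)U(z/\Lambda)$. The closure of the range of $U$ is compact and disjoint from $Y$, and $F_0(\infty)=1$. So there is $R_1$, independent of $\Lambda$, such that $F_2$ stays at a positive distance from $Y$ for $|z|\ge R_1$. For large $\Lambda$ we have $|F_2|<1$ when $|z|\le R_1$. Fix such a $\Lambda$.

Finally, let $g(x)=c\Lambda_1^{-1}\chi(x/\Lambda_1)$, with real $\chi\in C_0^\infty$ and $\int\chi=1$. Then $Sg=-c/z+O(z^{-2})$ at infinity and $\sup|Sg|=O(\Lambda_1^{-1})$. Choose the real number $c$ so that $F=F_2e^{Sg}=2j+O(z^{-2})$, and then take $\Lambda_1$ large. The function $f=\pi^{-1}\operatorname{Im}F$ is as required. QED.

## § 4. Perturbation theory. Part I: the family of profiles

For $j=2,\dots,n$ let $f_j^0$ be given by Proposition 3.1 with $Z=Z_j$, and put $F_j=2j+Sf_j^0$. Let $I=[-\rho,\rho]$ contain the supports of all the $f_j^0$.

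For $f=(f_2,\dots,f_n)$ write $\|f\|_{(k)}=\sum_j\sum_{l\le k}\|f_j^{(l)}\|_{L^2}$. Let $\mathcal B$ be the set of real smooth $f$ such that
$$\operatorname{supp}f_j\subset I,\qquad\int f_j=0,\qquad\|f-f^0\|_{(2)}\le\delta_0.$$
The number $\delta_0\in(0,1]$ will be chosen below.

**The background flow.** Fix $\chi\in C_0^\infty((0,6))$ with $0\le\chi\le1$ and $\chi=1$ on $[1,5]$. For $L\ge1$ put

$$t_j=j(2L+6),\qquad K(t)=\sum_{j=1}^n\lambda_j\chi(t-t_j-L).$$

The points $t_2,\dots,t_n$ cut the line into $n$ intervals, each containing one bump of $K$. On each interval, the bottom of the spectrum of $-\partial_t^2+1-K$ with Dirichlet conditions is positive for $\lambda_j=0$ and negative for $\lambda_j=2$. Choose $\lambda_j\in(0,2)$ to make it zero.

Suitable multiples of the ground states join into a solution $y$ of $y''=(1-K)y$. It decays at $\pm\infty$, and its zeros are $t_2,\dots,t_n$. The function $\Omega_0=e^{-t}y$ satisfies

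$$\Omega_0''+2\Omega_0'=-K\Omega_0,\qquad 0\le K\le2. \tag{4.1}$$

It is constant near $-\infty$ and is a multiple of $e^{-2t}$ near $+\infty$. Thus $\Omega_0\in\mathcal V_0$. On $[t_j-L,t_j+L]$, $j\ge2$, its vorticity is a constant $G_j\ne0$. Let $\sigma_j=\operatorname{sign}G_j$.

For part (iii) we change the last piece. Take $\lambda_n=0$, continue the solution past $t_n$, and normalize it so that $\Omega_0=1-e^{-2(t-t_n)}$ there. For $\tau=t-t_n-L\ge0$ replace it by the solution, with the same Cauchy data at $\tau=0$, of
$$\Omega_0''+2\Omega_0'=-\eta\,\chi_1(\tau)e^{-\alpha\tau}.$$
Here $\chi_1$ rises smoothly from $0$ to $1$ inside $(0,1)$, and $\eta>0$ is small. Then $\Omega_0\ge\frac12$ for $\tau\ge0$, and (4.1) still holds, with $K$ decaying exponentially. For large $t$ the vorticity is $2\Omega_0(+\infty)+c'e^{-\alpha t}$ with $c'>0$.

In both cases $|\Omega_0|$ has a positive lower bound on $\operatorname{supp}K$.

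**The layers.** Let $f\in\mathcal B$, and put $w_j(x)=\int_{-\infty}^xf_j$. This function is supported in $I$. Let $\varepsilon>0$ be small. Near each $t_j$, $j\geq 2$, remove the piece of the graph of $\Omega_0$ on which $|\Omega_0|\le\rho\varepsilon$. Replace it by the solution of

$$\Omega'=G_j-2\Omega+\varepsilon\sigma_jw_j(\Omega/\varepsilon)$$

running between the same two values. Translate the remaining pieces, together with $K$, along the $t$-axis so that they fit. We obtain a smooth profile $\Omega$, which belongs to $\mathcal V_0$ in case (ii).

Outside the layers $A=-K\Omega$. In the $j$-th layer we use the variables $x=\Omega/\varepsilon$ and $z=\mu/\varepsilon$. There

$$A\,dt=\varepsilon f_j(x)\,|dx|,\qquad V_\mu\,dt=\frac{f_j(x)}{x-z}\,|dx|. \tag{4.2}$$

**Lemma 4.1.** *There are $R$ and $m_*$, depending only on $f^0$ and $I$, with the following property. If $\varepsilon\le\varepsilon_0(L)$, $f\in\mathcal B$, $m\ge2$ and $\varepsilon z\in\mathcal U_m$, then $|z|<R$ and $m<m_*$.*

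Proof. For an eigenfunction $\psi$ we have

$$\int|\psi'|^2+m^2|\psi|^2+\frac{A(\Omega-\bar\mu)}{|\Omega-\mu|^2}|\psi|^2\,dt=0. \tag{4.3}$$

The imaginary part gives $\int A|\psi|^2|\Omega-\mu|^{-2}=0$. So $\bar\mu$ in the numerator may be replaced by $2\operatorname{Re}\mu$. Outside the layers,
$$A(\Omega-2\operatorname{Re}\mu)=-K|\Omega-\mu|^2+K|\mu|^2\ge-2|\Omega-\mu|^2.$$
If $|z|\ge2\rho$, then (4.2) yields
$$\int|\psi'|^2+(m^2-2)|\psi|^2\le\frac{10}{|z|}\sum_j\|f_j\|_{L^1}\,\|\psi\|_{L^\infty}^2.$$
The left side is at least $\|\psi\|_{L^\infty}^2$. This bounds $|z|$.

Now let $|z|<R$. For small $\varepsilon$ we have $|V_\mu|\le4$ outside the layers and $|dt/dx|\le1$ inside them. Let $x_0$ be the point of $I$ nearest to $z$, so that $|x-z|\ge|x-x_0|$ on $I$. Subtracting the value of $|\psi|^2$ at $x_0$, we bound the integral of $V_\mu|\psi|^2$ over the $j$-th layer by
$$|Sf_j(z)|\,\|\psi\|_{L^\infty}^2+2\|\psi\|_{L^\infty}\|\psi'\|_{L^2}\int\frac{|f_j(x)|\,dx}{|x-x_0|^{1/2}}\le C\|\psi\|_{L^\infty}\|\psi\|_{H^1}.$$
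Here $C$ does not depend on $L$ or $\varepsilon$. The sum over the layers is at most $\frac12\|\psi'\|_{L^2}^2+C\|\psi\|_{L^2}^2$. Now (4.3) bounds $m$. QED.

We enlarge these constants so that $m_*>n$, $R>2\rho$, and $|F_j(z)|\ge1$ for $|z|\ge R$. We then fix $\delta_0$ so small that, for some $c_*>0$,

$$|2m+Sf_j|\ge c_*\ \text{ on }\overline{\mathbb H}\qquad(f\in\mathcal B,\ \ 2\le m<m_*,\ \ m\ne j). \tag{4.4}$$

## § 5. Perturbation theory. Part II: proof of Theorem 1.1 (ii), (iii)

Let $\mathbb D=\{|z|\le2R\}$ and $X=[-R,R]$. Let $\mathcal O$ be the algebra of functions $u$ with the following properties:

- $u$ is holomorphic near $\mathbb D\setminus I$, and $u(\bar z)=\overline{u(z)}$;
- $u$ extends continuously from $\mathbb D\cap\mathbb H$ to its closure;
- the boundary values are smooth on $X$.

Put $\|u\|_{(k)}=\sup_{\mathbb D}|u|+\sum_{l\le k}\|u^{(l)}\|_{L^2(X)}$. The Leibniz rule and $H^1\subset L^\infty$ give

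$$\begin{aligned}\|uv\|_{(2)}&\le C\|u\|_{(2)}\|v\|_{(2)},\\ \|uv\|_{(k)}&\le C\big(\|u\|_{(2)}\|v\|_{(k)}+\|u\|_{(k)}\|v\|_{(2)}\big)+C_k\|u\|_{(k-1)}\|v\|_{(k-1)},\quad k\ge3,\end{aligned} \tag{5.1}$$

where $C$ is independent of $k$.

We say that a family $u=u[f]$, $f\in\mathcal B$, *has size $\delta$* if

$$\|u\|_{(2)}\le\delta,\qquad \|u\|_{(k)}\le\delta\|f\|_{(k)}+\Phi_k\big(\|f\|_{(k-1)}\big)\quad(k\ge3).$$

Here the $\Phi_k$ are increasing functions, which may depend on all parameters, including $L$ and $\varepsilon$. The same terminology applies to matrices, and to functions defined on $X$ only, for which the supremum is omitted.

By (5.1), a product of families of sizes $\delta$ and $\delta'$ has size $C\delta\delta'$. A function $u$ independent of $f$ has size $\|u\|_{(2)}$. The family $Sf_j$ has size $C$, because the Hilbert transform is bounded on $L^2$. Under (4.4) the family $(2m+Sf_j)^{-1}$ also has size $C$, since $(1/u)^{(k)}$ is $-u^{(k)}/u^2$ plus terms of lower order.

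Below $2\le m<m_*$. The constants $C$ are independent of $k,L,\varepsilon$, and the constants $C_L$ are independent of $k,\varepsilon$. Put

$$J(h)=\begin{pmatrix}1&0\\h&1\end{pmatrix},\qquad M=\begin{pmatrix}0&1\\m^2&0\end{pmatrix}.$$

**Lemma 5.1.** *Let $\mathcal T_j(z)$ be the transfer matrix of $(\psi,\psi')$ across the $j$-th layer, and let $\varepsilon\le\varepsilon_0(L)$. The entries of $\mathcal T_j$ belong to $\mathcal O$ and depend continuously on $f\in\mathcal B$ in the supremum norm. The family $\mathcal T_j-J(Sf_j)$ has size $C_L\varepsilon$.*

Proof. Write $\phi=\sigma_jf_j$ and $\tau(x)=(G_j-2\varepsilon x+\varepsilon\sigma_jw_j(x))^{-1}$, for $|x|\le3R$. The equation for $(\psi,p)$, $p=d\psi/dt$, is

$$\frac{d\psi}{dx}=\varepsilon\tau p,\qquad \frac{dp}{dx}=\varepsilon\tau m^2\psi+\frac{\phi(x)}{x-z}\psi .$$

Let $\mathcal T$ be its transfer matrix from $x=-\rho$ to $x=\rho$. It is holomorphic off $I$, symmetric under conjugation, and has determinant $1$. We have $\mathcal T_j=\mathcal T^{\sigma_j}$, so it suffices to compare $\mathcal T$ with $J(S\phi)$.

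For $z\in\mathbb H$ put

$$W(x,z)=\int_{-\infty}^x\frac{\phi(x')\,dx'}{x'-z}=\phi(x)\log(z-x)-\int_{-\infty}^x\phi'(x')\log(z-x')\,dx'.$$

In the variables $(\psi,p-W\psi)$ the system has the coefficient matrix

$$\varepsilon\tau N(W),\qquad N(W)=\begin{pmatrix}W&1\\m^2-W^2&-W\end{pmatrix}. \tag{5.2}$$

The map $(\phi,z)\mapsto W(\cdot,z)\in L^2(I)$ is continuous for $\phi\in H^1$ and $z\in\mathbb D\cap\overline{\mathbb H}$, and its norm is at most $C\|\phi\|_{H^1}$. This proves the continuity statements and the bound $\sup_{\mathbb D}|\mathcal T-J(S\phi)|\le C_L\varepsilon$.

To estimate derivatives for real $z\in X$, we integrate from $x=z-2R$ to $x=z+2R$. Outside $I$ the propagation is free. So the new transfer matrix differs from $\mathcal T$ by two factors $e^{\theta_\pm(z)M}$. The functions $\theta_\pm$ are smooth, independent of $f$, and $O(C_L\varepsilon)$ in $C^2(X)$.

Put $x=z+s$. The new matrix is $J(S\phi)Y_{2R}$, where

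$$\partial_sY_s=\varepsilon\,\tau(z+s)N(W_s)Y_s,\qquad Y_{-2R}=\mathrm{Id},\qquad W_s(z)=\int_{-2R}^s\frac{\phi(z+s')}{s'-i0}\,ds'.$$

The map $\phi\mapsto W_s$ is a Fourier multiplier with symbol bounded by $C\ell(s)$, where $\ell(s)=1+|\log|s||$. Hence $W_s$ has size $C\ell(s)$.

The $H^k$ norm of $\tau$ is controlled by that of $w_j$, and hence by $\|f\|_{(k-1)}$. So the coefficient $\varepsilon\tau N(W_s)$ has size $C_L\varepsilon\ell(s)^2$, with lower-order terms of the form $\ell(s)^2\Phi_k$. The function $\ell^2$ is integrable.

We regard the equation for $Y_s$ as a linear equation in the algebra of matrices over $H^k(X)$. Gronwall's inequality gives $\|Y_s-\mathrm{Id}\|_{(2)}\le C_L\varepsilon$. For $k\ge3$, (5.1) and induction on $k$ give
$$\|Y_s-\mathrm{Id}\|_{(k)}\le C_L\varepsilon\int_{-2R}^s\ell(s')^2\big(\|Y_{s'}-\mathrm{Id}\|_{(k)}+\|f\|_{(k)}\big)\,ds'+\Phi_k(\|f\|_{(k-1)}).$$
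A second application of Gronwall's inequality shows that $Y_{2R}-\mathrm{Id}$ has size $C_L\varepsilon$. QED.

**Lemma 5.2.** *Given $\delta>0$, one can choose $L$, and then $\varepsilon$, so that for all $f\in\mathcal B$ and $2\le m<m_*$ the function $D_m(\varepsilon z)$ is, in $\mathbb D\cap\mathbb H$, a nonzero constant multiple of*
$$\prod_{j=2}^n\big(2m+Sf_j(z)\big)+\tilde r_m(z).$$
*Here $\tilde r_m\in\mathcal O$ has size $\delta$ and depends continuously on $f$ in the supremum norm.*

Proof. The Wronskian is a product of the matrices $\mathcal T_j$, the transfer matrices across the pieces between the layers, and the Jost data of the two infinite pieces. We normalize the Jost data before translating the pieces. Then all factors except the $\mathcal T_j$ are independent of $f$.

These factors correspond to the potential $-K\Omega_0/(\Omega_0-\varepsilon z)$. For small $\varepsilon$ they are holomorphic in $|z|<3R$ and symmetric under conjugation. As $\varepsilon\to0$ they converge there uniformly to the corresponding quantities for the potential $-K$.

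Put $\mathbf e=(1,m)^T$ and $\mathbf e^*=(\frac12,\frac1{2m})$, and let $B_j$ be the transfer matrix across the $j$-th bump for the potential $-K$. By Lemma 5.1, up to a constant factor and an error whose size tends to zero with $\varepsilon$, the Wronskian is

$$\mathbf e^*B_n\,e^{LM}J(Sf_n)e^{LM}\,B_{n-1}\cdots B_2\,e^{LM}J(Sf_2)e^{LM}\,B_1\mathbf e. \tag{5.3}$$

The $B_j$ are bounded uniformly in $L$. Since $m^2-K>0$, a solution with data $(1,m)$ has $\psi\ge1$ and $\psi'\ge m$ afterwards. Therefore $\mathbf e^*B_j\mathbf e\ge1$.

In case (iii) the row $\mathbf e^*B_n$ is replaced by a multiple of $(-\psi_+',\psi_+)(t_n+L)$. Both entries of this row are positive. We normalize it so that its product with $\mathbf e$ is $1$, and it is then bounded uniformly in $L$.

Finally,
$$e^{LM}=e^{mL}\big(\mathbf e\mathbf e^*+O(e^{-2mL})\big),\qquad \mathbf e^*J(h)\mathbf e=1+\frac h{2m}.$$
So (5.3), divided by a positive constant, is $\prod_j(2m+Sf_j)$ plus a polynomial in the $Sf_j$, of degree at most one in each, with coefficients $O(e^{-2mL})$. Choose $L$ large and then $\varepsilon$ small. QED.

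Take $\delta$ small. By (4.4) and Lemmas 4.1 and 5.2, $\mathcal U_m=\emptyset$ for all $m>n$ and all $f\in\mathcal B$. For $m=j\le n$ we divide by the factors with index different from $j$. We find that $\varepsilon^{-1}\mathcal U_j$ is the set of zeros in $\{|z|<R\}\cap\mathbb H$ of

$$2j+Sf_j+r_j[f], \tag{5.4}$$

where $r_j\in\mathcal O$ has size $C\delta$ and is continuous in $f$ in the supremum norm. It remains to make (5.4) divisible by $F_j$.

**Lemma 5.3.** *For each $j$ there is a real-linear map $r\mapsto(g,\omega)$ on $\mathcal O$ with the following properties. The function $g$ is real and smooth, is supported in $I$, and has $\int g=0$. The function $\omega$ is holomorphic in $\{|z|<R\}\cap\mathbb H$, and there*
$$Sg+r=F_j\,\omega.$$
*Moreover $\sup|g|+\sup|\omega|\le C\sup|r|$. If a family $r$ has size $\delta$, then $g$ has size $C\delta$.*

Proof. Put
$$\omega^0(z)=\frac1{2\pi i}\oint_{|\zeta|=2R}\frac{r(\zeta)}{F_j(\zeta)}\,\frac{d\zeta}{\zeta-z},\qquad |z|<2R.$$
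In the annulus $R<|z|<2R$, the difference $r/F_j-\omega^0$ is the part of the Laurent series of $r/F_j$ with negative powers. Hence $F_j\omega^0-r$ extends holomorphically to the complement of $I$ and vanishes at infinity. It is symmetric under conjugation and has continuous boundary values on $I$. By Cauchy's formula it equals $Sg^0$, where
$$g^0=\omega^0f_j^0-\pi^{-1}\operatorname{Im}r\quad\text{on }X.$$
This function is smooth and is supported in $I$. Also $\|\omega^0f_j^0\|_{H^k}\le C_k\sup|r|$.

Fix a real $\chi\in C_0^\infty(I)$ with $\int\chi=1$. Then $F_jS\chi=S\tilde\chi$, where $\tilde\chi$ is real, smooth, supported in $I$, and $\int\tilde\chi=2j$. With $\lambda=-(2j)^{-1}\int g^0$, take $g=g^0+\lambda\tilde\chi$ and $\omega=\omega^0+\lambda S\chi$. The estimates follow from these formulas. QED.

**Completion of the proof.** Let $(g_j[f],\omega_j[f])$ correspond to $r_j[f]$, and define $\Psi(f)=f^0+g[f]$. For small $\delta$, the map $\Psi$ takes $\mathcal B$ into itself, $|\omega_j|<1$, and

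$$\|\Psi(f)\|_{(k)}\le\|f^0\|_{(k)}+\tfrac12\|f\|_{(k)}+\Phi_k(\|f\|_{(k-1)}),\qquad k\ge3.$$

Set $R_2=\|f^0\|_{(2)}+1$ and $R_k=2\|f^0\|_{(k)}+2\Phi_k(R_{k-1})$ for $k\geq 3$. The set
$$\mathcal K=\{f\in\mathcal B:\ \|f\|_{(k)}\le R_k\ \text{ for all }k\ge3\}$$
is nonempty, convex, compact in $H^2$, and invariant under $\Psi$. On $\mathcal K$ the $H^2$ topology coincides with the uniform one, so $\Psi$ is continuous there.

By Schauder's theorem $\Psi$ has a fixed point $f\in\mathcal K$. For this $f$, the function (5.4) equals
$$F_j+Sg_j+r_j=F_j(1+\omega_j).$$
Hence $\mathcal U_j=\varepsilon Z_j$, with multiplicities.

The profile $\Omega/\varepsilon$ proves (ii). For (iii) take $(\Omega-\Omega(+\infty))/\varepsilon$, and translate it in $t$ so that its vorticity is $e^{-\alpha t}$ for large $t$. QED.

## § 6. Structure of the spectrum for monotone profiles

Fix $\alpha\in(0,2)$. Let $\mathcal M$ be the class of real $\beta\in C^\infty(\mathbb R)$ such that $\beta=2-\alpha$ near $+\infty$, $\beta=N+2$ near $-\infty$ for some even $N\ge2$, and all zeros of $\beta$ are simple.

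For $\beta\in\mathcal M$ define $\Omega$ by
$$\Omega''=(\beta-2)\Omega',\qquad \Omega=e^{-\alpha t}/(2-\alpha)\ \text{ for large }t.$$
Then $\Omega'<0$, $A=\beta\Omega'$, and $\Omega=\Omega(-\infty)-c_0e^{Nt}$ near $-\infty$. Thus $\Omega\in\mathcal V_\alpha$.

For $d\in\mathbb R$ we have $V_{\Omega(d)}(t)=\beta(t)k(t,d)$, where

$$\frac1{k(t,d)}=\int_d^t\exp\Big(\int_t^\tau(\beta-2)\Big)\,d\tau. \tag{6.1}$$

So $k=(t-d)^{-1}+O(1)$ for $|t-d|\le1$, and $k=O(1)$ for $|t-d|\ge1$. The constants depend only on $\sup|\beta|$. In particular, $V_\mu$ is bounded uniformly for real $\mu\notin(0,\Omega(-\infty))$.

If $\beta(d)=0$, the potential $V_{\Omega(d)}$ is smooth and decays at $\pm\infty$. Let $-m_d^2$, $m_d\ge0$, be the bottom of the spectrum of $-\partial_t^2+V_{\Omega(d)}$ in $L^2(\mathbb R)$.

**Proposition 6.1.** *Let the integer $m\ge2$ be different from all the $m_d$. Then the number of points of $\mathcal U_m$, counted with multiplicities, is*
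$$\sum_{d:\ \beta(d)=0,\ m_d>m}\operatorname{sign}A'(d).$$

Proof. 1. *The quadratic form.* Let
$$Q_\mu(\psi)=\int|\psi'|^2+(m^2+V_\mu)|\psi|^2\,dt.$$
For $\psi\in C_0^\infty$, the substitution $y=\Omega(t)$ turns $\int V_\mu|\psi|^2$ into a Cauchy integral with a smooth compactly supported density. Its value at $\mu=\Omega(d)+i0$ is

$$\mathrm{p.v.}\!\int\beta(t)k(t,d)|\psi|^2\,dt-i\pi\beta(d)|\psi(d)|^2. \tag{6.2}$$

From the bounds on $k$ we get, for all real $\mu$,

$$\Big|\int V_\mu|\psi|^2\Big|\le C\|\psi\|_{L^\infty}\|\psi\|_{H^1}+C\|\psi\|_{L^2}^2\le\tfrac12\|\psi'\|_{L^2}^2+C\|\psi\|_{L^2}^2. \tag{6.3}$$

By the maximum principle (6.3) holds in $\overline{\mathbb H}$. By density, for each $\psi\in H^1$ the function $Q_\mu(\psi)$ is bounded and holomorphic in $\mathbb H$, and continuous on $\overline{\mathbb H}$.

Let $\mu$ be real, and let $\psi\in H^1$ vanish at the point where $\Omega=\mu$, if there is one. Then

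$$\int|\psi'|^2+V_\mu|\psi|^2\ge-\|\psi\|_{L^2}^2,\qquad Q_\mu(\psi)\ge c\|\psi\|_{H^1}^2. \tag{6.4}$$

Indeed, for test functions supported away from that point,
$$\int|\psi'|^2+(1+V_\mu)|\psi|^2=\int\varphi^2|(\psi/\varphi)'|^2,\qquad\varphi=e^t(\Omega-\mu).$$
These test functions are dense among the $\psi$ considered. The second inequality in (6.4) follows from the first and (6.3).

2. *The argument principle.* Let $\Pi=\{\mu\in\mathbb H:0<\operatorname{Re}\mu<\Omega(-\infty)\}$. For $\mu\in\Pi$ define $d$ by $\Omega(d)=\operatorname{Re}\mu$. By (1.2), $\mathcal U_m\subset\Pi$ and $\psi_\pm(d)\ne0$. Let $u_\mu$ equal $\psi_-/\psi_-(d)$ for $t\le d$ and $\psi_+/\psi_+(d)$ for $t\ge d$. Integration by parts gives

$$E(\mu):=Q_\mu(u_\mu)=\frac{2mD_m(\mu)}{\psi_-(d)\psi_+(d)}.$$

The denominator is continuous and does not vanish in $\Pi$. So the number of points of $\mathcal U_m$ in a rectangle in $\Pi$ is the winding number of $E$ along its boundary. We use rectangles that exhaust $\Pi$.

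3. *The top and the vertical sides.* Choose $[x_1,x_2]\subset(0,\Omega(-\infty))$ so that $\beta(d)$ equals one of its two positive limiting values whenever $\Omega(d)\notin[x_1,x_2]$.

For $\mu=\Omega(d)+i0$ write $\psi=\psi_0+\psi(d)e^{-|t-d|}$. By (6.3) and (6.4),
$$\operatorname{Re}Q_\mu(\psi)\ge c\|\psi\|_{H^1}^2-C|\psi(d)|^2.$$
Together with (6.2) and (6.4), this gives a constant $\Lambda$ such that
$$\operatorname{Re}Q_\mu(\psi)-\Lambda\operatorname{Im}Q_\mu(\psi)\ge c\|\psi\|_{H^1}^2\qquad\text{for all real }\mu\notin[x_1,x_2].$$
The left side is harmonic in $\mu$ and bounded by $C\|\psi\|_{H^1}^2$. It is therefore positive for all $\psi\ne0$ wherever the harmonic measure of $[x_1,x_2]$ is small. At such points $E(\mu)\notin(-\infty,0]$.

This covers the top side if it is high enough. It also covers the parts $\operatorname{Im}\mu\le\kappa_0$ of vertical sides close to those of $\Pi$, with a fixed $\kappa_0>0$. On the remaining parts, $\psi_-(d)\psi_+(d)/D_m(\mu)\to1$ uniformly as $d\to\pm\infty$, because $D_m$ has no zeros on the vertical sides of $\Pi$. There $E\to2m$. Thus $E$ avoids $(-\infty,0]$ on these three sides.

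4. *The bottom.* The function $u_\mu$ is determined by $u_\mu(d)=1$ and by its $Q_\mu$-orthogonality to $\{\psi:\psi(d)=0\}$.

A compact subset of $(0,\Omega(-\infty))$ is disjoint from $\Sigma_\delta$ for small $\delta$. So by Lemma 2.2, $Q_{\Omega(d)+i\kappa}$ converges as $\kappa\to0$ in the norm of forms on $H^1$, locally uniformly in $d$. By (6.2), (6.4) and the Lax–Milgram lemma, $E(\Omega(d)+i\kappa)$ converges locally uniformly to the continuous function

$$E_0(d)=\min_{\psi(d)=1}\operatorname{Re}Q_{\Omega(d)+i0}(\psi)-i\pi\beta(d).$$

This is real only when $\beta(d)=0$. At such a point it is positive if $m>m_d$, and negative if $m<m_d$ by (6.4).

As the bottom is traversed from left to right, $d$ decreases. So $E_0$ crosses the negative axis counterclockwise if $\beta'(d)<0$, and clockwise if $\beta'(d)>0$. Since $A'(d)=\beta'(d)\Omega'(d)$, the winding number is the stated sum. QED.

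## § 7. Construction of the monotone profiles

**Lemma 7.1.** *Let $b_0>0$, and let $2\le p\le q$ be integers. There is a smooth function $\beta_*$, equal to $b_0$ outside $[-1,1]$ and having exactly two zeros $a<b$, with $\beta_*'(a)<0<\beta_*'(b)$, such that the following holds. If $\beta\in\mathcal M$ coincides on some interval with a translate of $\beta_*|_{[-3,3]}$, then at the two corresponding zeros*
$$p-1<m_b<p,\qquad q<m_a<q+1.$$

Proof. Let $\sigma(d)$ be the lowest Dirichlet eigenvalue of $-\partial_t^2+V_{\Omega(d)}$ on $(d-2,d+2)$. By (6.1) it depends only on the restriction of $\beta$ to this interval.

Let $\chi_1=\cos(\pi(t-d)/4)$ on this interval and $\chi_1=0$ outside it, and put $\chi_2=(1-\chi_1^2)^{1/2}$. Then $\chi_2(d)=0$, and
$$|(\chi_1\psi)'|^2+|(\chi_2\psi)'|^2\le|\psi'|^2+\tfrac{\pi^2}{16}|\psi|^2.$$
Applying the first inequality in (6.4) to $\chi_2\psi$, we obtain
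$$-\sigma(d)\le m_d^2\le\max(-\sigma(d),1)+\pi^2/16.$$
It therefore suffices to make $\sigma(a)$ and $\sigma(b)$ lie within $\frac12$ of $-(q+\frac12)^2$ and $-(p-\frac12)^2$, respectively.

Let $k_0(t)$ be $k(t,0)$ for $\beta\equiv b_0$. Let $s(c)$ be the infimum, over $\psi\in H_0^1(-2,2)$ with $\|\psi\|_{L^2}=1$, of

$$\int|\psi'|^2+\mathrm{p.v.}\!\int b_0k_0|\psi|^2+c|\psi(0)|^2. \tag{7.1}$$

The function $s$ is finite, concave and nondecreasing, and $s(-\infty)=-\infty$. By compactness, $s(+\infty)$ is the infimum under the constraint $\psi(0)=0$. The argument for (6.4) gives $s(+\infty)\ge-1$. So there are $c_a<c_b$ with
$$s(c_a)=-(q+\tfrac12)^2,\qquad s(c_b)=-(p-\tfrac12)^2.$$

Choose a smooth $g>0$, equal to $b_0/(x^2-1)$ for large $|x|$, with
$$\int g=\frac{c_b-c_a}2,\qquad \lim_{r\to\infty}\int_{-r}^rxg\,dx=\frac{c_a+c_b}2.$$
To do this, take an even function with this tail and small integral, and add a nonnegative bump with the appropriate mass and center. For $B(x)=(x^2-1)g(x)$ we then have

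$$\mathrm{p.v.}\!\int\frac{B(x)-b_0}{x+1}\,dx=c_a,\qquad \mathrm{p.v.}\!\int\frac{B(x)-b_0}{x-1}\,dx=c_b. \tag{7.2}$$

Put $\beta_*(t)=B(t/\varepsilon)$, so that $a=-\varepsilon$ and $b=\varepsilon$. For $d=a$ or $d=b$ and $|t|<2$,

$$V_{\Omega(d)}(d+t)=\frac{b_0}t+\frac{\beta_*(d+t)-b_0}t+\beta_*(d+t)\Big(k(d+t,d)-\frac1t\Big).$$

By (6.1), the last term is uniformly bounded and converges almost everywhere to $b_0(k_0-1/t)$ as $\varepsilon\to0$. By (7.2), the principal value integral of the middle term against $|\psi|^2$ is $c_d|\psi(0)|^2+O(\varepsilon^{1/2})\|\psi\|_{H^1}^2$.

So the quadratic forms converge in norm on $H_0^1(-2,2)$ to (7.1) with $c=c_d$. Hence $\sigma(d)\to s(c_d)$. Take $\varepsilon$ small. QED.

By Proposition 6.1, the pair of zeros in Lemma 7.1 contributes $1$ to the count for $p\le m\le q$, and $0$ for every other integer $m\ge2$.

**Proof of Theorem 1.3.** Take $b_0=4$ in Lemma 7.1. Let $\beta=\beta_*$ for $t\le3$, and continue it by positive values so that $\beta=2-\alpha$ for large $t$. Then $N=2$, so $\Omega\in\mathcal C$. Proposition 6.1 and $\mathcal U_1=\emptyset$ give the result. QED.

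**Proof of Theorem 1.2.** The condition $\nu_1=0$ is necessary by § 1. For the converse, form a finite or infinite list $m(1),m(2),\dots$ in which each $m\ge2$ appears $\nu_m$ times. Start with a positive $\beta_0\in\mathcal M$ equal to $4$ near $-\infty$. It has no unstable eigenvalues.

Suppose that $\beta_{n-1}\in\mathcal M$ has been constructed and equals $2n+2$ near $-\infty$. Fix a smooth function $\theta_n$ on $(-\infty,0]$ that equals $2n+2$ near $0$ and $2n+4$ near $-\infty$. We require that it contain a translate of $\beta_*|_{[-3,3]}$ with $b_0=2n+4$ and $p=q=m(n)$, and that it be positive elsewhere.

For large $T_n>T_{n-1}+1$ (with $T_0=0$), put $\beta_n(t)=\theta_n(t+T_n)$ for $t\le-T_n$ and $\beta_n=\beta_{n-1}$ for $t\ge-T_n$. By Lemma 7.1 and Proposition 6.1, the corresponding profile $\Omega_n$ has, at each wave number $m$, as many unstable eigenvalues as there are indices $l\le n$ with $m(l)=m$.

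We have $\Omega_n=\Omega_{n-1}$ for $t\ge-T_n$. For $t\le-T_n$, the function $\Omega_n'$ is $e^{-2nT_n}$ times a fixed function of $t+T_n$, which is a multiple of $e^{(2n+2)(t+T_n)}$ near $-\infty$. So for large $T_n$,

$$|\Omega_n^{(k)}(t)|+|\Omega_{n-1}^{(k)}(t)|\le2^{-n}e^{nt}\qquad(t\le-T_n,\ \ 1\le k\le n+2). \tag{7.3}$$

As $T_n\to\infty$, $\Omega_n\to\Omega_{n-1}$ uniformly and $A_n\to A_{n-1}$ in $L^1$. Hence the functions $D_m$ of $\Omega_n$ converge to those of $\Omega_{n-1}$, locally uniformly in $\mathbb H$.

We can therefore choose the $T_n$ inductively, together with closed discs $B_l\subset\mathbb H$ of radii at most $2^{-l}$, so that:

- discs with the same wave number $m(l)$ are disjoint;
- the function $D_{m(l)}$ of $\Omega_l$ has exactly one zero in $B_l$, which is simple and interior;
- for every $n>l$, the functions $D_{m(l)}$ of $\Omega_n$ and of $\Omega_l$ differ on $\partial B_l$ by less than half the modulus of the latter.

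Indeed, by Rouché's theorem the old discs keep one zero each. By the count there is exactly one further zero at step $n$, and we surround it by $B_n$. If the list is finite, the proof is complete.

Otherwise, let $\Omega$ be the profile that equals $\Omega_n$ on $[-T_{n+1},\infty)$ for every $n$. By (7.3), all its derivatives are $O(e^{nt})$ as $t\to-\infty$, for every $n$. Its vorticity is therefore smooth at the origin of $\mathbb R^2$. Thus $\Omega\in\mathcal V_\alpha$ and $\Omega'<0$.

The functions $D_m$ of $\Omega_n$ converge locally uniformly to those of $\Omega$. By Rouché's theorem, the limit $D_m$ has one simple zero in each disc with wave number $m$. These discs cannot accumulate inside $\mathbb H$, because $D_m\not\equiv0$. By Hurwitz's theorem there are no other zeros. Hence $\#\mathcal U_m=\nu_m$ for all $m$. QED.
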